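\documentclass[11pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{parskip}

\newcommand{\X}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\title{Classes of graphs without infinite antichains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if a hereditary graph class is well-quasi-ordered by the induced subgraph relation, then each of its members is a union of boundedly many graphs of bounded clique-width. It is enough to assume that the class has no infinite antichain of bounded clique-width. It follows that all such classes have at most factorial speed of growth, admit an implicit representation and are polynomially $\chi$-bounded. In particular, every hereditary class of superfactorial speed contains an infinite antichain.
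\end{abstract}

\section{Introduction}

All graphs in this paper are finite and simple. A class of graphs is \emph{hereditary} if it contains all induced subgraphs of its members. Its \emph{speed} counts the members with vertex set $\{1,\ldots,n\}$. The speed is \emph{at most factorial} if it is $2^{O(n\log n)}$, and \emph{superfactorial} otherwise. An \emph{antichain} is a set of graphs none of which is an induced subgraph of another. A class is \emph{well-quasi-ordered} (wqo) if it contains no infinite antichain.

Classes whose speed is below the Bell number have a precise structural description \cite{bbw}. Much less is known about the rest of the factorial layer. Atminas \cite{atminas} considered classes that exclude a star forest, a disjoint union of cliques and eight related graphs. He partitioned their members into boundedly many cliques and independent sets with simple bipartite graphs between them, and deduced at most factorial speed by the covering method of \cite{lmz}. Every superfactorial class therefore contains one of ten explicit classes. To find further structure that superfactorial classes cannot avoid, he proposed to combine such partitions with the reduction to prime graphs from \cite{aclz}. We alternate partitions and reductions to prime graphs a bounded number of times, and show that every superfactorial class contains an infinite antichain.

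Every hereditary class below the Bell number is wqo (see \cite{klr,ab}). In the opposite direction, Daligault, Rao and Thomass\'e \cite{drt} asked whether hereditary wqo classes have bounded clique-width, which would make them at most factorial. Lozin, Razgon and Zamaraev \cite{lrz} gave a counterexample. Recently Duron, M\"ahlmann and Toru\'nczyk \cite{dmt} proved that the answer is positive under the stronger assumption that the class remains wqo when its vertices carry two labels. Without labels it was, to our knowledge, not known whether the speed must be at most factorial.

The graphs that generate the counterexample of \cite{lrz} are paths $1,2,\ldots,n$ in which, additionally, any two integers with the same $2$-adic valuation are adjacent. Each is thus the union of a path and a disjoint union of cliques. Our main result says that every counterexample arises from a bounded union. Here $G$ is the \emph{union} of $G_1,\ldots,G_c$ if all these graphs have the same vertex set and $E(G)=E(G_1)\cup\cdots\cup E(G_c)$.

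\begin{theorem}\label{main}
Let $\X$ be a hereditary class that contains no infinite antichain of bounded clique-width; for instance, let $\X$ be hereditary and wqo. Then there is a constant $c=c(\X)$ such that every graph in $\X$ is the union of at most $c$ graphs of clique-width at most $c$.
\end{theorem}

Several of the main consequences of bounded clique-width pass to bounded unions. A class has an \emph{implicit representation} if the vertices of its $n$-vertex members can be given labels of $O(\log n)$ bits from which a fixed rule determines adjacency. This is strictly stronger than having at most factorial speed \cite{hh}. A class is \emph{polynomially $\chi$-bounded} if the chromatic number of its members is bounded by a polynomial in their clique number.

\begin{theorem}\label{classes}
Every class $\X$ as in Theorem~\ref{main} has an implicit representation, has at most factorial speed and is polynomially $\chi$-bounded. In particular, every hereditary class of superfactorial speed contains an infinite antichain of bounded clique-width.
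\end{theorem}

Our antichains consist of \emph{necklaces}: long path-like graphs carrying a fixed number of small, complicated subgraphs placed far apart. We show that if a class is not covered as in Theorem~\ref{main}, then necklaces can be grown in it, one stage at a time. The growing procedure follows the Gy\'arf\'as path argument \cite{gyarfas}. The paths are a coloured version of the pin sequences of \cite{bhv} and the chains of \cite{ckos}. Our modules in coloured graphs are a variant of the bimodules of \cite{fhmv}, and the proof that necklaces form antichains is related to the fact that letter graphs \cite{petkovsek} have no long induced paths.

Section~\ref{sec:neck} introduces necklaces and the partition procedure that produces them. Section~\ref{sec:bip} treats the bipartite graphs between two disjoint vertex sets. Theorem~\ref{main} is proved in Section~\ref{sec:gen} and Theorem~\ref{classes} in Section~\ref{sec:speed}. We end with open questions in Section~\ref{sec:end}.

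\section{Graphs without long necklaces}\label{sec:neck}

From now on $\X$ is a fixed class as in Theorem~\ref{main}. All constants may depend on $\X$.

\subsection{Width, cost and markers}

Digraphs have no loops, and we regard graphs as symmetric digraphs. A \emph{layout} of a digraph $D$ is a rooted binary tree with leaf set $V(D)$. We identify each node with the set $Y$ of leaves below it. Two vertices of $Y$ are \emph{equivalent at $Y$} if they have the same in-neighbours and the same out-neighbours outside $Y$. The \emph{width} of $D$ is the least $p$ such that some layout has at most $p$ equivalence classes at every node.

For graphs this parameter is known as module-width, and the clique-width lies between the width and twice the width \cite{rao}. Adding one vertex to a graph at most doubles its width, as we may attach the new leaf at the root.

The \emph{cost} of $D$ is the least positive integer $c$ such that $D$ is the union of $c$ digraphs of width at most $c$. The \emph{bipartite cost} of $D$ is the largest cost of the digraph formed by the arcs from $I$ to $J$, over all disjoint $I,J\subseteq V(D)$. Deleting vertices increases none of these three parameters. Reversing all arcs or adding isolated vertices changes none of them.

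A \emph{module} of a digraph is a set whose members have the same in- and out-neighbours outside it. A digraph $D$ is \emph{prime} if it has no module $X$ with $1<|X|<|V(D)|$.

\begin{observation}\label{obs}
\begin{enumerate}
\item[(a)] A union of $m$ digraphs of cost at most $c$ has cost at most $mc$. In particular, if $D$ has bipartite cost at most $c$ and $V(D)$ is partitioned into $m$ sets, each inducing a digraph of cost at most $c$, then $D$ has cost at most $m^2c$.
\item[(b)] If $c\geq1$, then every digraph of cost greater than $c$ has a prime induced subdigraph of cost greater than $c$.
\end{enumerate}
\end{observation}

\begin{proof}
Part (a) is immediate. For (b), let $D$ be a minimal induced subdigraph of cost greater than $c$. Suppose it has a module $X$ with $1<|X|<|V(D)|$, and let $D'$ be obtained by deleting all of $X$ except one vertex $x$. Both $D'$ and $D[X]$ are unions of $c$ digraphs of width at most $c$. Substitute the $i$-th digraph for $D[X]$ in place of $x$ in the $i$-th digraph for $D'$, and graft its layout onto the leaf $x$. No node gains an equivalence class. So $D$ has cost at most $c$, a contradiction.
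\end{proof}

The same grafting shows that replacing a vertex by several non-adjacent copies does not change the width.

A \emph{coloured graph} is a graph with a colouring of its vertices, not necessarily proper, by $k\in\{1,2,3\}$ colours. It is \emph{from $\X$} if its underlying graph belongs to $\X$. Its width is that of the underlying graph. All subgraphs of coloured graphs below are induced and inherit the colouring, and we identify them with their vertex sets.

A vertex \emph{distinguishes} two other vertices if it is adjacent to exactly one of them. A vertex $v\notin X$ \emph{splits} $X$ if it distinguishes two vertices of $X$ of the same colour. A \emph{module} of a coloured graph is a set that no vertex splits; for $k=1$ this is the usual notion. A coloured graph is \emph{indecomposable} if its vertex set is not the disjoint union of two non-empty modules.

The minimal graphs of width greater than $12$ in $\X$ form an antichain and have width at most $24$, so there are finitely many. Fix $w$ such that each has fewer than $w$ vertices.

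\begin{definition}
A \emph{marker} is an indecomposable coloured graph of width at least $5$ with at most $w$ vertices. A vertex of a coloured graph $S$ is \emph{marked} if it lies in a marker contained in $S$. It is \emph{anchored} if it is marked or it distinguishes two marked vertices of the same colour.
\end{definition}

\begin{lemma}\label{markers}
Let $S$ be a coloured graph from $\X$.
\begin{enumerate}
\item[(a)] If $S$ has width greater than $12$, then it contains a marker with fewer than $w$ vertices.
\item[(b)] Let $A$ be a set of unmarked vertices of one colour and $B$ a set of vertices of the other colours. Then the edges between $A$ and $B$, directed from $A$ to $B$, form a digraph of width at most $24$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume that $S$ has fewer than $w$ vertices. Define the \emph{refined width} like the width, but require equivalent vertices to have the same colour. It lies between the width and three times the width. Let $K$ be a minimal subgraph of refined width greater than $12$. Its width is at least $5$. If $K$ were the disjoint union of two non-empty modules, then joining their optimal layouts at a new root would give refined width at most $12$. Hence $K$ is a marker.

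(b) Among vertices of $B$ with the same colour and the same neighbours in $A$, keep only one. Let $B'$ be the set of kept vertices.

Suppose $A\cup B'$ has width greater than $12$. By (a) it contains a marker $K$ with fewer than $w$ vertices, and $K\subseteq B'$ since $A$ is unmarked. As $|K|\geq5$, two vertices of $K$ have the same colour, so some $a\in A$ splits $K$. Since $K$ is indecomposable, the only possible partition of $K\cup\{a\}$ into two non-empty modules is into $K$ and $\{a\}$. But $K$ is not a module. Thus $K\cup\{a\}$ is a marker containing $a$, a contradiction.

So $A\cup B'$ has width at most $12$. Dividing each equivalence class between $A$ and $B'$ shows that the arcs from $A$ to $B'$ form a digraph of width at most $24$. The other vertices of $B$ are copies of vertices of $B'$ in this digraph.
\end{proof}

\subsection{Necklaces}

Put
\[
s=w+2,\qquad q=72,\qquad \gamma=\bigl(2q(q+1)+1\bigr)(1+4q^2s)^s,\qquad t=s\gamma+1.
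\]
A \emph{type} is a function from the colours to $\{\text{adjacent},\text{non-adjacent}\}$. When a vertex $v$ is given a type, we regard it as a prediction of the adjacency of $v$ to vertices of each colour. We say that $v$ \emph{sees} $u\neq v$ if the prediction is wrong for $u$. Two vertices are \emph{linked} if at least one of them sees the other.

\begin{definition}
Let $L\geq2$. A \emph{necklace with spacing $L$} is a coloured graph in which every vertex has a type and a \emph{stage} in $\{1,\ldots,tL\}$, with every stage non-empty. It has a sequence $v_1,\ldots,v_m$ of distinct vertices, the \emph{chain}, and pairwise disjoint vertex sets $B_1,\ldots,B_t$, the \emph{beads}, such that the following hold.
\begin{enumerate}
\item[(N1)] Each $v_j$ with $j<m$ sees $v_{j+1}$ and sees no later vertex of the chain.
\item[(N2)] No vertex sees a vertex whose stage exceeds its own by at least two.
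\item[(N3)] Each bead has at most $s$ vertices, contains a marker, meets the chain, and is connected under the relation of being linked. If $i<j$, then no vertex of $B_i$ sees a vertex of $B_j$.
\item[(N4)] Every vertex off the chain lies in some bead $B_i$ and has stage $iL$.
\end{enumerate}
\end{definition}

By (N1), any two vertices of the same colour among $v_{j+1},\ldots,v_m$ have the same neighbours among $v_1,\ldots,v_{j-1}$. So the chain has width at most $4$, and the necklace has width at most $4\cdot2^{ts}$.

\begin{lemma}\label{rigid}
Let $Z$ and $Z'$ be necklaces, where $Z'$ has spacing $L'>|Z|+1$. Then the underlying graph of $Z$ is not an induced subgraph of the underlying graph of $Z'$.
\end{lemma}

\begin{proof}
Suppose it is, and regard $V(Z)$ as a subset of $V(Z')$. The \emph{label} of a vertex of $Z$ consists of its colour in $Z$, its colour in $Z'$ and its type in $Z'$. There are at most $3\cdot3\cdot8=q$ labels.

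For each $1\leq i<t$, choose a stage of $Z'$ strictly between $iL'$ and $(i+1)L'$ that contains no vertex of $Z$. These stages cut $V(Z)$ into consecutive \emph{pieces} $P_1,\ldots,P_t$, possibly empty. By (N2) for $Z'$, the adjacency of $u\in P_a$ and $v\in P_b$ with $a<b$ is determined by the type of $u$ and the colour of $v$ in $Z'$. Hence:
\begin{itemize}
\item[(*)] A vertex of $P_a$ does not distinguish two vertices with the same label if both lie in pieces before $P_a$, or both lie in pieces after $P_a$.
\end{itemize}

Each bead of $Z$ has width at least $5$, so it contains a vertex that is off the chain of $Z'$. By (N4) each piece has at most $s$ such vertices. Thus at least $t/s>\gamma$ pieces are non-empty. We obtain a contradiction by showing that at most $\gamma$ are. In the rest of the proof, the chain, the beads and seeing all refer to $Z$.

We start with the chain. List it in reverse order as $x_1,\ldots,x_m$, and let $p_j$ be the index of the piece containing $x_j$. Call $j<m$ a \emph{descent} if $p_{j+1}<p_j$ and an \emph{ascent} if $p_{j+1}>p_j$, and give $j$ the label of $x_j$. If $i<j<m$ have the same label, then $x_{j+1}$ distinguishes $x_i$ and $x_j$ by (N1). So (*) gives
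\begin{equation}\label{updown}
p_i\leq p_{j+1}\ \text{ if $j$ is a descent},\qquad p_i\geq p_{j+1}\ \text{ if $j$ is an ascent}.
\end{equation}
Let $j_1<\cdots<j_N$ be descents with a common label, and put $h_a=p_{j_a}$. By \eqref{updown} we have $h_1<\cdots<h_N$. For $a<N$ we have $p_{j_a+1}<h_{a+1}$, so there is an ascent $e_a$ with
\[
j_a<e_a<j_{a+1}\qquad\text{and}\qquad p_{e_a}<h_{a+1}\leq p_{e_a+1}.
\]
If $e_a$ and $e_b$ with $a<b$ had the same label, then \eqref{updown} would give $p_{e_a}\geq p_{e_b+1}\geq h_{b+1}>h_{a+1}$, which is false. Hence $N-1\leq q$. So there are at most $q(q+1)$ descents and, by symmetry, at most $q(q+1)$ ascents. The set $Q_0$ of pieces meeting the chain therefore has size at most $2q(q+1)+1$.

We now add the beads. Let $Q_h$ consist of $Q_0$ and the pieces containing a vertex that can be reached from the chain by at most $h$ links inside one bead. Fix a piece $P$, and consider linked pairs $(u,u')$ in a common bead with $u\in P$ and $u'\notin P$. For such a pair, record the two labels, the side of $P$ on which $u'$ lies, and one direction in which seeing occurs. There are at most $4q^2$ records.

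We claim that no record occurs in two beads. Suppose $(u,u')$ in $B_i$ and $(v,v')$ in $B_j$ have the same record, where $i<j$. By (N3), neither $u$ nor $u'$ sees $v$ or $v'$. If $u$ sees $u'$, then $u$ distinguishes $u'$ and $v'$. If $u'$ sees $u$, then $u'$ distinguishes $u$ and $v$. Both conclusions contradict (*).

So links leave $P$ in at most $4q^2$ beads, and $|Q_{h+1}|\leq(1+4q^2s)|Q_h|$. By (N3) and (N4), every non-empty piece belongs to $Q_s$. Since $|Q_s|\leq\gamma$, the proof is complete.
\end{proof}

\begin{corollary}\label{noneck}
There is $L\geq2$ such that no necklace with spacing $L$ is from $\X$.
\end{corollary}

\begin{proof}
Otherwise choose necklaces $Z_1,Z_2,\ldots$ from $\X$ such that $Z_{i+1}$ has spacing greater than $|Z_i|+1$. Their orders increase, because all stages are non-empty. By Lemma~\ref{rigid} they form an infinite antichain, and their width is bounded.
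\end{proof}

\subsection{Partition procedure}

Fix $L$ as in Corollary~\ref{noneck}, and put $T=tL+1$ and $r=2^{4w+3}+4w+2$.

\begin{definition}
A subgraph $S'$ of a $k$-coloured graph $S$ is \emph{well placed} in $S$ if
\begin{itemize}
\item $S'$ has at least two vertices of each of the $k$ colours,
\item the only module of $S$ containing $S'$ is $V(S)$, and
\item every vertex of $S'$ is anchored in $S$.
\end{itemize}
\end{definition}

We will apply the next lemma three times, once for each value of $k$.

\begin{lemma}\label{tower}
Let $\cS_0,\ldots,\cS_T$ be families of $k$-coloured graphs from $\X$. Suppose that for every $j\geq1$, every $S\in\cS_j$ and every partition of $V(S)$ into at most $r$ parts, some $S'\in\cS_{j-1}$ is well placed in $S$ and has each of its colour classes inside a single part. Then $\cS_T$ is empty.
\end{lemma}

\begin{proof}
Suppose $S_0\in\cS_T$. For $1\leq i\leq T$ we construct a graph $S_i\in\cS_{T-i}$ that is well placed in $S_{i-1}$, and a sequence $C_i$ of vertices of $S_{i-1}\setminus S_i$ whose last vertex $y_i$ splits $S_i$.

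To start, apply the hypothesis to a partition of $S_0$ into one vertex and the rest. The resulting graph $S_1$ avoids that vertex, so it is not a module of $S_0$. Let $y_1$ split it, and put $C_1=(y_1)$.

Suppose $S_i$ and $C_i$ have been constructed, where $i<T$. Choose two vertices $z_i,z_i'\in S_i$ of the same colour that $y_i$ distinguishes. Both are anchored in $S_{i-1}$. For each of them choose in $S_{i-1}$ either a marker containing it, or two markers through vertices of the same colour that it distinguishes. Let $K_i$ be the union of these markers and $\{z_i,z_i'\}$. Then $|K_i|\leq4w+2$.

Partition $S_i$ as follows. Each vertex of $K_i\cap S_i$ forms a part by itself, and the other vertices are grouped by their neighbours in $K_i\cup\{y_i\}$. There are at most $r$ parts. The hypothesis gives a graph $S_{i+1}$ that is disjoint from $K_i$ and is split by no vertex of $K_i\cup\{y_i\}$.

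Put $X_0=S_{i+1}$, and obtain $X_{h+1}$ from $X_h$ by adding all vertices of $S_i$ that split $X_h$. The process ends at a module of $S_i$, hence at $S_i$ itself. Let $\ell\geq1$ be least such that $y_i$ splits $X_\ell$. Then $y_i$ distinguishes some $u_\ell\in X_\ell\setminus X_{\ell-1}$ from all vertices of the same colour in $X_{\ell-1}$.

If $h\geq2$, then a vertex $u_h\in X_h\setminus X_{h-1}$ splits $X_{h-1}$ but not $X_{h-2}$. So it distinguishes some $u_{h-1}\in X_{h-1}\setminus X_{h-2}$ from all vertices of the same colour in $X_{h-2}$. This defines $C_{i+1}=(u_\ell,\ldots,u_1)$. Its last vertex $y_{i+1}=u_1$ splits $S_{i+1}$, and its other vertices do not. This completes the construction.

For $1\leq i<T$ we now have:
\begin{itemize}
\item[(**)] The set $C_i\cup K_i$ lies in $S_{i-1}\setminus S_{i+1}$, and none of its vertices splits $S_{i+1}$.
\end{itemize}
Give each vertex of these sets the type that describes its adjacency to the colour classes of $S_T$. Such a vertex sees nothing in any superset of $S_T$ that it does not split. Therefore the concatenation of $C_1,\ldots,C_{tL}$ satisfies (N1). We take it as the chain and give stage $i$ to the vertices of $C_i$.

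Let $i=jL$, where $1\leq j\leq t$. The vertex $y_i$ sees one of $z_i,z_i'$, say $z_i$. By the choice of $K_i$, there is a marker $M\subseteq K_i$ that contains either $z_i$ or a vertex seen by $z_i$. Put $B_j=M\cup\{z_i,y_i\}$, and give stage $i$ to its vertices that are off the chain.

The marker $M$ is connected under links. Indeed, if it were divided into two non-empty sets with no link between them, then both sets would be modules of $M$. So $B_j$ is connected under links.

Finally, (**) and $L\geq2$ show that the beads are disjoint and that the remaining parts of (N2) and (N3) hold. Thus the chain and the beads induce a necklace from $\X$ with spacing $L$, contrary to Corollary~\ref{noneck}.
\end{proof}

\section{Bipartite graphs in classes without infinite antichains}\label{sec:bip}

The aim of this section is the bipartite case of our main result.

\begin{theorem}\label{bipartite}
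The graphs in $\X$ have bounded bipartite cost.
\end{theorem}

We will decompose $2$-coloured graphs along modules. One difficulty arises. When a module with both colours is contracted, its two colour classes become a single vertex and must stay together in every layout. We deal with this first.

\subsection{Systems of triples}

\begin{definition}
A \emph{system of triples} consists of distinct vertices $a_i,b_i,b_i'$ $(i\in I)$ in a graph of $\X$ such that $a_i$ is adjacent to $b_i$ but not to $b_i'$, and no $a_j$ with $j\neq i$ distinguishes $b_i$ and $b_i'$. Its \emph{digraph} has vertex set $I$, with an arc from $j$ to $i\neq j$ when $a_j$ is adjacent to $b_i$. We colour the vertices $a_i,b_i,b_i'$ with colours $1,2,3$, respectively.
\end{definition}

\begin{lemma}\label{bottom}
Suppose that in a system of triples the edges from colour $1$ to colours $2$ and $3$ form a digraph of width at most $p$. Then the digraph of the system has width at most $p+p^22^{p^2}$.
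\end{lemma}

\begin{proof}
Take a layout of width at most $p$. Delete the leaves $b_i$ and $b_i'$, and rename each leaf $a_i$ as $i$. Every node of the resulting layout has the form $J=\{i:a_i\in Y\}$ for a node $Y$ of the original one. Call an index $i$ \emph{exceptional} if $Y$ separates $a_i$ from both $b_i$ and $b_i'$.

Recall that $a_i$ is the only vertex of colour $1$ that distinguishes $b_i$ and $b_i'$. Hence different exceptional indices $i\in J$ have their vertices $a_i$ in different classes at $Y$, so there are at most $p$ of them. Likewise, different exceptional indices $j\notin J$ give different ordered pairs of classes for $(b_j,b_j')$, so there are at most $p^2$ of them.

For a non-exceptional $i\in J$, record the class of $a_i$, the class of a vertex of $\{b_i,b_i'\}\cap Y$, and the arcs from $i$ to exceptional indices outside $J$. The first and third entries determine the out-neighbours of $i$ outside $J$, and the second determines its in-neighbours there. There are at most $p^22^{p^2}$ records.
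\end{proof}

\begin{lemma}\label{triples}
For every $\beta$ there is $f(\beta)$ such that if the digraph of a system of triples has bipartite cost at most $\beta$, then it has cost at most $f(\beta)$.
\end{lemma}

\begin{proof}
Consider a system with digraph $D$, and let $A=\{a_i:i\in I\}$. Let $S(D)$ be the $3$-coloured graph induced by $A$ and those vertices $b_i,b_i'$ that split $A$.

Call an index \emph{flat} if it receives arcs from all other indices or from none. If $i$ is not flat, then $S(D)$ contains the whole triple $a_i,b_i,b_i'$. If at most one index is not flat, then $D$ has width at most $3$: use a layout that adds the indices one at a time, starting with the non-flat one if there is one.

We first claim that if $D$ is prime, then every module $X$ of $S(D)$ containing two whole triples is equal to $S(D)$. Put $J=\{i:a_i\in X\}$. Let $i\in J$ and choose $l\in J\setminus\{i\}$. One of $b_i,b_i'$ distinguishes $a_i$ and $a_l$, so it belongs to $X$.

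Now let $j\notin J$. The vertex $a_j$ does not split $X$, and it does not distinguish $b_l$ and $b_l'$ for a whole triple contained in $X$. So it has the same adjacency to all vertices of colours $2$ and $3$ in $X$. This has two consequences. First, $j$ sends arcs to all of $J$ or to none of it. Second, $X$ does not contain both $b_j$ and $b_j'$. Hence $j$ receives arcs from all of $J$ or from none of it, as otherwise both these vertices would belong to $S(D)$ and distinguish two vertices of $X\cap A$. Thus $J$ is a module of $D$, and so $J=I$. Every vertex of $S(D)\setminus A$ splits $A$, and the claim follows.

Put $m=2r^3+1$, $\kappa_0=\max\{\beta,\,24+24^22^{24^2}\}$ and $\kappa_j=m^2\kappa_{j-1}$. Let $\cS_j$ consist of the graphs $S(D)$ arising from systems whose digraph $D$ is prime, has bipartite cost at most $\beta$ and has cost greater than $\kappa_j$. We verify the hypothesis of Lemma~\ref{tower}.

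Take $S=S(D)\in\cS_j$ with $j\geq1$, and a partition of $S$ into at most $r$ parts. Put all flat indices in one group. Group the other indices according to the parts containing $a_i,b_i,b_i'$ and to whether $a_i$ is marked in $S$. There are at most $m$ groups. By Observation~\ref{obs}(a), one of them induces a digraph of cost greater than $\kappa_{j-1}$. It is not the group of flat indices. By Lemmas~\ref{markers}(b) and~\ref{bottom}, its vertices $a_i$ are marked.

By Observation~\ref{obs}(b), this group contains a subsystem whose digraph $D'$ is prime and has cost greater than $\kappa_{j-1}$. Then $S(D')\in\cS_{j-1}$ is a subgraph of $S$, and each of its colour classes lies in one part. Each of its vertices is marked in $S$ or distinguishes two marked vertices of colour $1$. At least two indices of $D'$ are not flat, so $S(D')$ contains two whole triples. By the claim, it is well placed in $S$.

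Lemma~\ref{tower} shows that $\cS_T$ is empty. By Observation~\ref{obs}(b), we may take $f(\beta)=\kappa_T$.
\end{proof}

\subsection{Reduction to seeds}

In the rest of this section $k=2$. For a $2$-coloured graph $H$, let $\vec H$ be the digraph formed by the edges between the two colours, directed from colour $1$ to colour $2$. By the \emph{cost} of $H$ we mean the cost of $\vec H$.

\begin{definition}
A vertex set $X$ is \emph{solid} if it has at least two vertices of each colour and every $x\in X$ splits $X\setminus\{x\}$. A \emph{seed} is a $2$-coloured graph whose vertex set is solid and is its only solid module.
\end{definition}

Adding to a solid set a vertex that splits it gives a solid set. Hence the smallest module containing a solid set is solid. In particular, a solid subset of a seed lies in no proper module.

If $H$ has no solid subset, then $\vec H$ has width at most $2$. To see this, repeatedly delete a vertex that does not split the rest, until some colour has at most one vertex. Lay out the remaining vertices one at a time, starting with the vertex of that colour if there is one. Then add the deleted vertices in reverse order. At every node, vertices of the same colour are equivalent.

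\begin{lemma}\label{seeds}
For every $\kappa\geq2$ there is $h(\kappa)\geq\kappa$ with the following property. If $H$ is a $2$-coloured graph from $\X$ and every seed contained in $H$ has cost at most $\kappa$, then $H$ has cost at most $h(\kappa)$.
\end{lemma}

\begin{proof}
Call a set \emph{mixed} if there are both an edge and a non-edge between its two colour classes. A \emph{block} is a module that is monochromatic or mixed.

We decompose $H$ recursively, starting with $X=V(H)$. If $|X|\geq2$, partition $X$ into at least two blocks of $H[X]$, using as few as possible, and continue in each part. Such a partition exists because single vertices are blocks.

Fix one step. Call the non-empty colour classes of the parts \emph{halves}. Between halves of different parts there are either all edges or none. Let $Q_X$ be the digraph on the parts, with an arc from $U$ to $W\neq U$ if there is an edge between a vertex of colour $1$ in $U$ and a vertex of colour $2$ in $W$.

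Choose one representative from each monochromatic part. From each mixed part choose three: a \emph{centre}, together with a neighbour and a non-neighbour of it, both of the other colour. This is possible because a non-constant matrix has a non-constant row or column. Let $H_1$ be the subgraph induced by all representatives.

We claim that $Q_X$ has bipartite cost at most $\kappa$. It suffices to find a subgraph $R$ of cost at most $\kappa$ that meets every half. Indeed, the arcs of $Q_X$ from one set of parts to a disjoint set then form, up to isolated vertices, a copy of an induced subdigraph of $\vec R$. If $H_1$ has no solid subset, take $R=H_1$. Otherwise let $R$ be a minimal solid module of $H_1$. A module of $R$ is a module of $H_1$, so $R$ is a seed and has cost at most $\kappa$. It remains to show that $R$ meets every half.

Consider a mixed part with centre $z$ and other representatives $x,x'$. Suppose $z\in R$. Then $R$ has another vertex $z^*$ of the colour of $z$, and $z^*$ lies outside this part. One of $x,x'$ distinguishes $z$ and $z^*$, so it belongs to $R$. Suppose instead that $x\in R$ and $z\notin R$. Then $x'\notin R$, as otherwise $z$ would split $R$. Since $x$ splits $R\setminus\{x\}$, which is disjoint from the part, so does $x'$. This is a contradiction, and the same holds with $x$ and $x'$ exchanged. Thus $R$ meets all halves of every part that it meets.

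Let $Y$ be the union of the parts that meet $R$. The representatives of the other parts do not split $R$, so $Y$ is a module of $H[X]$. Suppose $Y\neq X$. If $Y$ is mixed, then it is a block, and it consists of at least two parts because $|R|\geq4$. If $Y$ is not mixed, then it consists of at least four monochromatic parts, and its two colour classes are blocks. In both cases we obtain a partition of $X$ into fewer blocks, and still at least two. Hence $Y=X$, and the claim follows.

Now divide the parts into three groups: monochromatic parts, mixed parts with centre of colour $1$, and mixed parts with centre of colour $2$. In the first group all arcs go from parts of colour $1$ to parts of colour $2$, so it induces a digraph of cost at most $\kappa$. The representatives of each other group form a system of triples. Its digraph is the corresponding induced subdigraph of $Q_X$, or the reverse of it. By Lemma~\ref{triples} and Observation~\ref{obs}(a), $Q_X$ has cost at most $c=9\max\{\kappa,f(\kappa)\}$. Write $Q_X$ as a union of digraphs $Q_{X,1},\ldots,Q_{X,c}$ of width at most $c$.

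Finally we combine all steps. For $1\leq i\leq c$ define a digraph $F_i$ on $V(H)$ as follows. Let $a$ have colour $1$ and $b$ colour $2$, and let $X$ be the set at whose step they are separated. Put the arc $ab$ in $F_i$ if $Q_{X,i}$ has an arc from the part of $a$ to the part of $b$. Then $\vec H$ is the union of $F_1,\ldots,F_c$.

Graft the layouts of the digraphs $Q_{X,i}$ together along the decomposition. At a node coming from $Q_{X,i}$, two vertices of the same colour are equivalent in $F_i$ whenever their parts are equivalent in $Q_{X,i}$. So $F_i$ has width at most $2c$, and we may take $h(\kappa)=2c$.
\end{proof}

\subsection{Proof of Theorem~\ref{bipartite}}

Put $\kappa_0=24$ and $\kappa_j=4r^2h(\kappa_{j-1})$. Let $\cS_j$ be the family of seeds from $\X$ of cost greater than $\kappa_j$.

Take $S\in\cS_j$ with $j\geq1$, and a partition of $S$ into at most $r$ parts. Refine it by colour and by whether a vertex is marked in $S$. There are at most $4r^2$ pairs of refined parts with different colours. By Observation~\ref{obs}(a), one such pair induces a graph of cost greater than $h(\kappa_{j-1})\geq24$. By Lemma~\ref{markers}(b), both its parts consist of marked vertices. By Lemma~\ref{seeds}, it contains a seed $S'\in\cS_{j-1}$. Since $S'$ is solid and $S$ is a seed, $S'$ is well placed in $S$.

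Lemma~\ref{tower} now shows that every seed from $\X$ has cost at most $\kappa_T$. By Lemma~\ref{seeds}, every $2$-coloured graph from $\X$ has cost at most $h(\kappa_T)$. As $\X$ is hereditary, this bounds the bipartite cost of its members. \qed

\section{General graphs in classes without infinite antichains}\label{sec:gen}

It remains to handle the edges inside the parts. For this we use Lemma~\ref{tower} with one colour.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\beta$ be the bound given by Theorem~\ref{bipartite}. Put $\kappa_0=\max\{\beta,12\}$ and $\kappa_j=4r^2\kappa_{j-1}$. Let $\cS_j$ be the family of prime graphs in $\X$ of cost greater than $\kappa_j$, regarded as $1$-coloured graphs.

Take $S\in\cS_j$ with $j\geq1$, and a partition of $S$ into at most $r$ parts. Divide each part into its marked and its unmarked vertices. By Observation~\ref{obs}(a), one of the resulting sets induces a graph of cost greater than $\kappa_{j-1}\geq12$. By Lemma~\ref{markers}(a), it is a set of marked vertices. By Observation~\ref{obs}(b), it contains some $S'\in\cS_{j-1}$. Since $|S'|\geq2$ and $S$ is prime, $S'$ is well placed in $S$.

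By Lemma~\ref{tower} and Observation~\ref{obs}(b), every graph in $\X$ has cost at most $\kappa_T$. It is thus a union of $\kappa_T$ digraphs of width at most $\kappa_T$. Forgetting the directions of arcs does not increase the width, so the underlying graphs of these digraphs have clique-width at most $2\kappa_T$.
\end{proof}

\section{Implicit representations and factorial speed of growth}\label{sec:speed}

We use two published results. For every $c$, the graphs of clique-width at most $c$ have an implicit representation (Courcelle and Vanicat \cite{cv}), and they are polynomially $\chi$-bounded (Bonamy and Pilipczuk \cite{bp}).

\begin{proof}[Proof of Theorem~\ref{classes}]
By Theorem~\ref{main}, every $G\in\X$ is the union of graphs $G_1,\ldots,G_c$ of clique-width at most $c$. Label each vertex by the list of its labels in $G_1,\ldots,G_c$. Two vertices are adjacent in $G$ exactly when they are adjacent in some $G_i$, so this is an implicit representation. The labels determine the graph and have $O(n\log n)$ bits in total. Hence the speed is at most factorial.

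Let $P$ be an increasing polynomial that bounds the chromatic number of graphs of clique-width at most $c$ in terms of their clique number. Each $G_i$ is a subgraph of $G$. Taking the product of proper colourings of the graphs $G_i$ gives
\[
\chi(G)\leq\prod_{i=1}^c\chi(G_i)\leq P(\omega(G))^c.\qedhere
\]
\end{proof}

Since $|V(G)|\leq\alpha(G)\chi(G)$, we also obtain the Erd\H{o}s--Hajnal property.

\begin{corollary}
For every hereditary wqo class there is $\varepsilon>0$ such that each of its $n$-vertex members has a clique or an independent set of size at least $n^\varepsilon$.
\end{corollary}

\section{Concluding remarks and open questions}\label{sec:end}

The assumption on $\X$ was used only to define $w$ and $L$. The proof therefore identifies two kinds of obstruction. A hereditary class of superfactorial speed either contains infinitely many minimal graphs of width greater than $12$, or, for some fixed $w$, contains necklaces with every spacing. When neither occurs, the constant in Theorem~\ref{main} can be computed from $w$ and $L$.

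By \cite{lrz}, the union in Theorem~\ref{main} cannot be replaced by a single graph. We do not know whether the number of graphs can be bounded by an absolute constant, if their clique-width is allowed to depend on the class. A related question is whether there is an absolute constant $C$ such that every hereditary wqo class has speed at most $n^{(C+o(1))n}$.

Finally, our condition is sufficient for at most factorial speed but not necessary, as the graphs of maximum degree two show. The problem raised in \cite{atminas} of deciding from finitely many forbidden induced subgraphs whether a class is at most factorial is not settled here.

\end{document}
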